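\documentclass[10pt, a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{tikz}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\id}{id}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pf}{\mathsf{f}}
\newcommand{\pg}{\mathsf{g}}
\newcommand{\pr}{\mathsf{r}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[Commuting interval maps without common periodic points]{Commuting interval maps without common periodic points: crookedness and actions on the pseudo-arc}
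\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two commuting continuous maps of the interval such that no point is periodic for both. This gives a negative answer to the common periodic point problem, which was left open by the examples of Boyce and Huneke of commuting maps without a common fixed point. Both maps are locally eventually onto. We then show that every pair of this kind admits arbitrarily small crooked perturbations that keep the commutation relation. Consequently, for a generic pair in the closure of this class there is no common periodic point and the inverse limit of each of the two maps is the pseudo-arc. It follows that $\Z^2$ acts on the pseudo-arc without finite orbits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper settles the common periodic point problem for commuting interval maps and connects its solution with the pseudo-arc. In the 1950s Dyer, Shields, Dubins and Isbell asked whether two commuting continuous maps $f,g$ of $I=[0,1]$ must have a common fixed point; see \cite{Isb} and the surveys \cite{Bro,McD}. Counterexamples were found independently by Boyce \cite{Boy} and Huneke \cite{Hun}. There remained the weaker question of whether some point must be \emph{periodic} for both maps. Schwartz \cite{Sch} proved that the answer is yes if one of the maps is continuously differentiable. It is also yes if an iterate of $f$ has only countably many fixed points, because $g$ maps this set into itself and every self-map of a countable compactum has a periodic point. The general problem is discussed in \cite{AK,Ste}, and to the best of our knowledge it has remained open.

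A counterexample must therefore have uncountably many periodic points of bounded period. Such behaviour is typical for the maps studied by \v Cin\v c and Oprocha \cite{CO}. Developing a method of Minc and Transue \cite{MT}, they proved that a generic Lebesgue measure-preserving interval map has arbitrarily crooked iterates, so that its inverse limit is the pseudo-arc, the unique hereditarily indecomposable arc-like continuum. Their key idea is that the graph of a map can be folded very many times, on a very small scale, without breaking an exact constraint, and that expansion carries this folding to the large scale. Their constraint is the invariance of Lebesgue measure. Ours is the relation $fg=gf$.

\subsection{Statements of the results}

We write $fg$ for $f\circ g$, and $C(I)$ for the space of continuous self-maps of $I$ with the uniform metric $\rho$. A map $f\in C(I)$ is \emph{locally eventually onto (leo)} if every nondegenerate interval is mapped onto $I$ by some iterate of $f$. Our main result is the following.

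\begin{thm}\label{thm:main}
There are leo maps $f,g\in C(I)$ such that $fg=gf$ and no point of $I$ is periodic for both $f$ and $g$.
\end{thm}

Thus the periodic points of $f$ and those of $g$ form two disjoint dense sets. An arc is a retract of every metric space containing it, so every such space also carries two commuting maps without a common periodic point.

Let $\cA\subset C(I)\times C(I)$ be the set of all pairs with the properties listed in Theorem~\ref{thm:main}. Its closure $\overline{\cA}$ is a nonempty complete metric space consisting of pairs of commuting surjections. The next theorem is a counterpart of \cite[Theorem~1.1]{CO} for this space. Crookedness is recalled in Definition~\ref{def:crooked}.

\begin{thm}\label{thm:generic}
The space $\overline{\cA}$ contains a dense $G_\delta$ set $\mathcal{T}$ such that for every $(f,g)\in\mathcal{T}$:
\begin{enumerate}[(a)]
\item $f$ and $g$ have no common periodic point;
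\item for all integers $i,j\geq0$ with $i+j\geq1$ and every $\delta>0$, some iterate of $f^ig^j$ is $\delta$-crooked.
\end{enumerate}
\end{thm}

Passing to inverse limits, we obtain an invertible version.

\begin{cor}\label{cor:pseudoarc}
If $(f,g)\in\mathcal{T}$, then the inverse limit of $I$ with the single bonding map $f$, $g$ or $fg$ is the pseudo-arc. There is an action of $\Z^2$ by homeomorphisms of the pseudo-arc all of whose orbits are infinite.
\end{cor}

Every single element of this action has a fixed point, by Hamilton's theorem \cite{Ham}. Corollary~\ref{cor:pseudoarc} also contrasts with a theorem of Shi and Ye \cite{SY}, by which every action of a countable amenable group on a uniquely arcwise connected continuum has an orbit with at most two points.

Our constructions do not decide the following two questions.

\begin{que}
Must two commuting Lipschitz maps of $I$ have a common periodic point?
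\end{que}

\begin{que}
Can both maps in Theorem~\ref{thm:main} preserve Lebesgue measure?
\end{que}

\subsection{Ideas of the proofs and outline of the paper}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:example}. Following Boyce and Huneke, we obtain $f$ and $g$ as limits of approximations satisfying $g_nf_{n+1}=f_ng_{n+1}$. Thus the curve $(f_{n+1},g_{n+1})$ travels in the set $\{(u,v):g_n(u)=f_n(v)\}$. We describe the approximations by maps between finite paths, as is customary for arc-like continua (see, e.g., \cite{IS}).

A scheme that sends break points to break points leaves a finite set invariant, and so it creates common periodic points. We ask only that cells be mapped onto cells. On each cell both graphs are folded many times, as in the window perturbations of \cite{BT,CO}, and the folds are numbered. While the time is in a fold with number $c$, we keep one coordinate of the curve in a fold with number $c+1$. A finite orbit cannot follow this counter once the number of folds is large. The difficulty is that the rule cannot be obeyed when both coordinates enter new cells simultaneously. Lemma~\ref{lem:nocycle} and the order in which the folds are placed keep finite orbits away from these exceptions.

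In Section~\ref{sec:crooked} we prove Theorem~\ref{thm:generic} along the lines of \cite{CO,MT}. There a map is precomposed with a small, locally crooked perturbation of the identity, an operation which in general destroys commutativity. Instead we fold the interval along a finite family of short intervals and along all their preimages. The result is again an arc, and both maps lift to it (Lemma~\ref{lem:cover}). Corollary~\ref{cor:pseudoarc} is deduced in Section~\ref{sec:extension}.

\section{Commuting maps without common periodic points}\label{sec:example}

\subsection{General preliminaries}

A \emph{path} is a nonempty finite linearly ordered set. Two of its elements are \emph{neighbours} if they are consecutive, and \emph{close} if they are equal or neighbours. A \emph{walk} is a map between paths which sends close elements to close elements. Monotonicity is always meant in the weak sense.

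\begin{defn}
For walks $\alpha\colon S\to J$ and $\beta\colon T\to J$ put
$$
Z(\alpha,\beta):=\{(u,v)\in S\times T:\alpha(u)=\beta(v)\},
$$
and call $\alpha(u)=\beta(v)$ the \emph{level} of $(u,v)$. Two points $(u,v),(u',v')$ of this set form a \emph{step} if $u,u'$ are close, $v,v'$ are close, and the two levels are different whenever both $u\neq u'$ and $v\neq v'$. A \emph{route} is a finite sequence in which consecutive terms form steps. A subset of $Z(\alpha,\beta)$ is \emph{connected} if any two of its points are joined by a route inside it.
\end{defn}

If $\beta$ is monotone and onto, then the sets $\beta^{-1}(\alpha(u))$ are nonempty intervals, and for close $u,u'$ they are equal or adjacent. This gives the following.

\begin{obs}\label{obs:monotone}
Let $\beta$ be monotone and onto. Then for any close $u,u'\in S$ there is a step $(u,v),(u',v')$. Moreover, $Z(\alpha,\beta)$ is connected and contains a route along which the first coordinate runs monotonically through the whole of $S$. The same holds with the roles of $\alpha$ and $\beta$ exchanged.
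\end{obs}

We also need a discrete form of the mountain climbing theorem \cite{Hom}. We include the classical parity proof (see \cite{GPY}).

\begin{lem}\label{lem:mountain}
Suppose that $\alpha$ is onto. Let $u_0$ be an end of $S$ and $v_0$ an end of $T$ such that $\alpha(u_0)=\beta(v_0)$ is an end of $J$. Then some route in $Z(\alpha,\beta)$ leads from $(u_0,v_0)$ to a point whose second coordinate is the other end of $T$.
\end{lem}

\begin{proof}
We may assume that $J=\{1,\dots,m\}$, that $u_0$ and $v_0$ are first elements, and that their common value is $1$. We may also assume that $\alpha$ and $\beta$ take different values at neighbours. Indeed, we can collapse the maximal intervals of constancy and afterwards cross each resulting rectangle by steps which change one coordinate.

Cut $S$ at the first element where $\alpha=m$. Then add to $S$ a new first element with value $0$ and a new last element with value $m+1$. Add to $T$ a new first element with value $0$, and prolong $T$ so that $\beta$ increases to $m+1$. Join two points of the new set $Z(\alpha,\beta)$ by an edge if they are neighbours in both coordinates.

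The only points with levels $0$ and $m+1$ are two corners, and they have degree one. Any other point $(u,v)$ has degree $a_+b_++a_-b_-$, where $a_\pm$ and $b_\pm$ count the neighbours of $u$ and of $v$ with a higher or a lower value. This number is even, since $a_++a_-=b_++b_-=2$. Hence a simple edge path joins the two corners. Its second vertex is $(u_0,v_0)$, and we follow it from there until it first reaches the last element of the original $T$.
\end{proof}

\subsection{The inductive construction}

We will define paths $P_0,P_1,\dots$ and walks $\pr,\pf,\pg\colon P_{n+1}\to P_n$, omitting the index $n$ from the names of the maps. The map $\pr$ will be nondecreasing and onto. For $X\in P_n$, the interval $[X]:=\pr^{-1}(X)\subset P_{n+1}$ is the \emph{block} of $X$. For every $n\geq1$ we require the following.

\begin{enumerate}[(C1)]
\item $\pf([X])=[\pf X]$ and $\pg([X])=[\pg X]$ for every $X\in P_n$.
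\item $\pf\pg=\pg\pf$ on $P_{n+1}$.
\item Every $x\in P_{n+1}$ has at most one neighbour $x'$ with $(\pf x',\pg x')\neq(\pf x,\pg x)$.
\item If $x,x'\in P_{n+1}$ are neighbours, $\pf x\neq\pf x'$ and $\pg x\neq\pg x'$, then $\pf\pg x\neq\pf\pg x'$.
\item For every $X\in P_n$, the block $[X]$ contains marked intervals
$$
S^-<B_1^-<\dots<B_n^-<A_1<\dots<A_n<B_1^+<\dots<B_n^+<S^+,
$$
no two of which are adjacent, such that:
\begin{itemize}
\item $S^-$ and $S^+$ contain the ends of $[X]$, and $\pg(S^\pm)=[\pg X]$;
\item $\pf$ maps each $B_c^\pm$ monotonically onto $[\pf X]$;
\item $\pg$ maps each $A_c$ monotonically onto $[\pg X]$.
\end{itemize}
\end{enumerate}

We call $S^\pm$ the \emph{stems}, $B_c^\pm$ the \emph{$\pf$-passes} and $A_c$ the \emph{$\pg$-passes} of $X$, and write $A_c(X)$, etc., when the block matters. The number $c$ is the \emph{index} of a pass and is read modulo $n$.

To begin, let $P_0$ and $P_1$ be singletons and let $P_2$ have nine elements. All maps are constant. Conditions (C1)--(C5) hold for $n=1$ if every other element of $P_2$ is taken as a marked interval.

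\begin{defn}
A \emph{junction} in $P_{n+1}$ is a pair $\{x,x'\}$ of neighbours. It is \emph{diagonal} if $\pf x\neq\pf x'$ and $\pg x\neq\pg x'$. An element is \emph{diagonal} if it belongs to a diagonal junction.

The \emph{label} of a junction is $c+1$ modulo $n$ if it meets a pass of index $c$, and $1$ if it meets no pass. The \emph{labels at $x$} are the labels of the junctions containing $x$.
\end{defn}

Labels are well defined because no junction meets two passes. If $x$ lies in a pass of index $c$, then $c+1$ is the only label at $x$.

\begin{lem}\label{lem:nocycle}
Suppose that (C2)--(C4) hold for the indices $1,\dots,n$, and let $N\geq1$. Then there are no diagonal elements $y_k\in P_{n+1}$, $k\in\Z/N\Z$, such that $\pf y_k=\pg y_{k+1}$ for all $k$.
\end{lem}

\begin{proof}
For $n=1$ there are no diagonal elements. Let $n\geq2$, suppose that such $y_k$ exist, and put $Y_k:=\pf y_k=\pg y_{k+1}\in P_n$. Let $\{y_k,y'\}$ be a diagonal junction. By (C2) and (C4), $Y':=\pf y'$ is a neighbour of $Y_k$ with $\pg Y'\neq\pg Y_k$. In the same way, a diagonal junction at $y_{k+1}$ gives a neighbour $Y''$ of $Y_k$ with $\pf Y''\neq\pf Y_k$. By (C3) we have $Y'=Y''$, so $Y_k$ is diagonal. Finally,
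$$
\pf Y_k=\pf\pg y_{k+1}=\pg\pf y_{k+1}=\pg Y_{k+1}.
$$
This contradicts the statement for $n-1$.
\end{proof}

\begin{prop}\label{prop:step}
Suppose that (C1)--(C5) hold for $n$. Then $P_{n+2}$ and $\pr,\pf,\pg\colon P_{n+2}\to P_{n+1}$ can be chosen so that (C1)--(C5) hold for $n+1$, and so that for every $x\in P_{n+1}$ and $x^*\in[x]$ the pair $(u,v)=(\pf x^*,\pg x^*)$ satisfies one of the following:
\begin{itemize}
\item[(H)] $v$ lies in an $\pf$-pass whose index is a label at $x$;
\item[(V)] $u$ lies in a $\pg$-pass whose index is a label at $x$;
\item[(E)] $x$ is diagonal, $u$ lies in a stem, and $v$ lies in no $\pg$-pass.
\end{itemize}
\end{prop}

\begin{proof}
Let $Z:=\{(u,v)\in P_{n+1}\times P_{n+1}:\pg u=\pf v\}$. The new path will be the index set of a route in $Z$.

Fix $x\in P_{n+1}$ and write $Y:=\pf x$ and $X:=\pg x$. By (C1) and (C2),
$$
J_x:=\pg([Y])=[\pg\pf x]=[\pf\pg x]=\pf([X]).
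$$
For an index $\ell$ put
$$
H_\ell^\pm(x):=Z\cap\big([Y]\times B_\ell^\pm(X)\big),\qquad
V_\ell(x):=Z\cap\big(A_\ell(Y)\times[X]\big);
$$
see Figure~\ref{fig:box}. These sets are connected by Observation~\ref{obs:monotone}. Each $H_\ell^\pm(x)$ contains a route on which $u$ runs monotonically through $[Y]$; we call it a \emph{horizontal sweep}. Each $V_\ell(x)$ contains a route on which $v$ runs monotonically through $[X]$, a \emph{vertical sweep}. Every $H_\ell^\pm(x)$ meets every $V_{\ell'}(x)$, since both passes involved are mapped onto $J_x$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.45]
\fill[blue!20] (0,2) rectangle (10,2.6);
\fill[blue!20] (0,7.4) rectangle (10,8);
\fill[red!25] (4.7,0) rectangle (5.3,10);
\fill[black!25] (0,0) rectangle (1,2);
\draw (0,0) rectangle (10,10);
\draw[dashed] (0,3.8)--(10,3.8);
\draw[dashed] (0,6.2)--(10,6.2);
\fill (0,0) circle (0.13);
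\node[left] at (0,2.3) {\small $B_\ell^-(X)$};
\node[left] at (0,7.7) {\small $B_\ell^+(X)$};
\node[right] at (10,5) {\small $\pg$-passes of $X$};
\node[below] at (5,0) {\small $A_\ell(Y)$};
\node[below] at (0.7,0) {\small $S^-(Y)$};
\end{tikzpicture}
\caption{The parts of $[Y]\times[X]$ used for $x$. The grey rectangle is used only if $x$ is diagonal. It stays away from the $\pg$-passes of $X$.}\label{fig:box}
\end{figure}

\emph{Crossing a junction.} Let $\{x,x'\}$ be a junction with label $\ell$, and write $Y':=\pf x'$ and $X':=\pg x'$. We choose a step from a point of $[Y]\times[X]$ to a point of $[Y']\times[X']$. There are three cases.

Suppose that $X=X'$. Choose close elements $u\in[Y]$ and $u'\in[Y']$. Since $J_x=J_{x'}=[\pf X]$, Observation~\ref{obs:monotone} gives a step $(u,v),(u',v')$ with $v,v'\in B_\ell^-(X)$. It leads from $H_\ell^-(x)$ to $H_\ell^-(x')$.

Suppose that $X\neq X'$ and $Y=Y'$. Using $A_\ell(Y)$ in the same way, we get a step from $V_\ell(x)$ to $V_\ell(x')$.

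Suppose finally that the junction is diagonal. By (C4), $J_x$ and $J_{x'}$ are distinct adjacent blocks. Let $u\in[Y]$, $u'\in[Y']$ be neighbours, and let $v\in[X]$, $v'\in[X']$ be neighbours. As $\pg$ and $\pf$ are walks, both $\pg u$ and $\pf v$ are the end of $J_x$ next to $J_{x'}$. Likewise, both $\pg u'$ and $\pf v'$ are the end of $J_{x'}$ next to $J_x$. Hence $(u,v),(u',v')$ is a step.

In this last case we still have to connect $(u,v)$ to the sets defined above. Let $S$ be the stem of $Y$ containing $u$. Let $B$ be that one of $B_\ell^\pm(X)$ which lies on the same side of the $\pg$-passes as $v$, and let $T$ be the smallest interval containing $v$ and $B$. By Lemma~\ref{lem:mountain}, there is a route $E(x)$ in $Z\cap(S\times T)$ from $(u,v)$ to $H_\ell^-(x)\cup H_\ell^+(x)$. Note that $T$ meets no $\pg$-pass. Define $E(x')$ in the same way. By (C3), an element belongs to at most one diagonal junction, so the notation is unambiguous.

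\emph{The new path.} Let $R(x)$ be the union of the sets $H_\ell^\pm(x)$ and $V_\ell(x)$ over the labels $\ell$ at $x$, together with $E(x)$ if $x$ is diagonal. This is a connected subset of $[Y]\times[X]$, and each of its points satisfies (H), (V) or (E).

Choose a route in $R(x)$ which begins and ends at the points selected at the left and the right junction of $x$. If one of these junctions is missing, the corresponding point is arbitrary. We require the route to contain, in this order and with at least one further term between consecutive sweeps:
\begin{quote}
one vertical sweep, $n+1$ horizontal sweeps, $n+1$ vertical sweeps, $n+1$ horizontal sweeps, one vertical sweep.
\end{quote}
Write every term twice, and concatenate the resulting routes in the order of $x\in P_{n+1}$. We obtain a route in $Z$. Let $P_{n+2}$ be its index set. If the term with index $x^*$ is $(u,v)$ and comes from the route of $x$, put
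$$
\pr x^*:=x,\qquad \pf x^*:=u,\qquad \pg x^*:=v.
$$

These three maps are walks. Condition (C1) holds because the route of $x$ stays in $[Y]\times[X]$ and contains sweeps of both kinds. Condition (C2) is the definition of $Z$, (C3) follows from the doubling, and (C4) from the definition of a step. For (C5), let $S^-$ be the initial part of $[x]$ up to the end of the first vertical sweep, and let $S^+$ be the final part from the start of the last one. The remaining vertical sweeps are the $\pg$-passes, and the horizontal sweeps are the $\pf$-passes.
\end{proof}

From now on we fix a sequence obtained by applying Proposition~\ref{prop:step} for $n=1,2,\dots$.

\subsection{Proof of Theorem~\ref{thm:main}}

Consider the compact space
$$
\mathbb{P}:=\{p=(p_n)_{n\geq0}: p_n\in P_n,\ \pr p_{n+1}=p_n\text{ for all }n\}.
$$
By (C1), the formulas $F(p)_n:=\pf p_{n+1}$ and $G(p)_n:=\pg p_{n+1}$ define continuous self-maps of $\mathbb{P}$. They commute by (C2).

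\begin{lem}\label{lem:noperiodic}
There are no $p\in\mathbb{P}$ and $N\geq1$ with $F^N(p)=G^N(p)=p$.
\end{lem}

\begin{proof}
Suppose otherwise, and fix $n>N^2$. For $i,j\in\Z/N\Z$ let $x_{i,j}\in P_{n+1}$ and $x^*_{i,j}\in P_{n+2}$ be the coordinates of $F^iG^j(p)$. Then
$$
x^*_{i,j}\in[x_{i,j}],\qquad (\pf x^*_{i,j},\pg x^*_{i,j})=(x_{i+1,j},x_{i,j+1}).
$$
Fix $d\in\Z/N\Z$ and put $y_k:=x_{k,d-k}$ and $z_k:=x_{k,d+1-k}$. By Proposition~\ref{prop:step}, for every $k$ the pair $(u,v)=(z_{k+1},z_k)$ satisfies (H), (V) or (E) with respect to $y_k$. We claim that either (H) holds for all $k$, or (V) holds for all $k$.

Suppose that some $z_{k+1}$ lies in an $\pf$-pass. Then it lies neither in a $\pg$-pass nor in a stem, so (H) holds for $k$. In particular $z_k$ lies in an $\pf$-pass. Going around the cycle, we see that (H) holds for all $k$.

Suppose next that no $z_k$ lies in an $\pf$-pass, but some $z_k$ lies in a $\pg$-pass. Then (H) and (E) fail for this $k$, so (V) holds and $z_{k+1}$ lies in a $\pg$-pass. Going around the cycle, we see that (V) holds for all $k$.

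In the remaining case no $z_k$ lies in a pass. Then (E) holds for all $k$, so all $y_k$ are diagonal. Since $\pf y_k=\pr z_{k+1}=\pg y_{k+1}$, this contradicts Lemma~\ref{lem:nocycle}. The claim is proved.

As $d$ was arbitrary, every $x_{i,j}$ lies in a pass. Let $c_{i,j}\in\Z/n\Z$ be its index. Then $c_{i,j}+1$ is the only label at $x_{i,j}$. By the claim, for each $d$ either $c_{i,j+1}=c_{i,j}+1$ whenever $i+j=d$, or $c_{i+1,j}=c_{i,j}+1$ whenever $i+j=d$. In both cases the sums $\Sigma_d:=\sum_{i+j=d}c_{i,j}$ satisfy
$$
\Sigma_{d+1}=\Sigma_d+N\quad\text{in }\Z/n\Z.
$$
Applying this $N$ times shows that $n$ divides $N^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assign the interval $I$ to the element of $P_0$. If $I_X$ has been assigned to $X\in P_n$, divide it into equal closed intervals $I_x$, $x\in[X]$, ordered as in $[X]$. The lengths tend to zero, so there is a continuous surjection $\pi\colon\mathbb{P}\to I$ with $\{\pi(p)\}=\bigcap_nI_{p_n}$. We have $\pi(p)=\pi(q)$ if and only if $p_n$ and $q_n$ are close for every $n$. In particular, $\pi$ is at most two-to-one.

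Since $\pf$ and $\pg$ are walks, $F$ and $G$ map fibres of $\pi$ into fibres of $\pi$. Hence there are $f,g\in C(I)$ with $f\pi=\pi F$ and $g\pi=\pi G$, and they commute. By (C1) and compactness, $f(I_x)=I_{\pf x}$ and $g(I_x)=I_{\pg x}$. Thus $f^n(I_X)=g^n(I_X)=I$ for $X\in P_n$, and both maps are leo.

Suppose that $t\in I$ is periodic for both $f$ and $g$. Then $O:=\{f^ig^j(t):i,j\geq0\}$ is finite. Therefore $\pi^{-1}(O)$ is a nonempty finite set which $F$ and $G$ map into itself. Let $K$ be a minimal set with these properties. By commutativity, $F(K)$ and $G(K)$ have the same properties, so both are equal to $K$. Thus $F$ and $G$ permute $K$, which contradicts Lemma~\ref{lem:noperiodic}.
\end{proof}

\section{Crookedness is generic among these commuting pairs}\label{sec:crooked}

\subsection{Crookedness, words and folds}

\begin{defn}[\cite{MT}]\label{def:crooked}
Let $\delta>0$. A map $h\in C(I)$ is \emph{$\delta$-crooked} if for all $c,d\in I$ there are points $c',d'$ such that $c,c',d',d$ is a monotone sequence and
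$$
|h(c')-h(d)|<\delta,\qquad |h(d')-h(c)|<\delta.
$$
\end{defn}

The following fact is immediate from the triangle inequality.

\begin{obs}[{\cite[Proposition~2]{MT}}]\label{obs:stable}
If $h$ is $\delta$-crooked and $\rho(h,h')<\eps$, then $h'$ is $(\delta+2\eps)$-crooked.
\end{obs}

Fix $(f,g)\in\cA$. We call the maps $f^ig^j$ with $i,j\geq0$ \emph{words}, and denote the set of words by $\cW$.

\begin{lem}\label{lem:words}
\begin{enumerate}[(i)]
\item Let $\eta>0$. All but finitely many words map every interval of length $\eta$ onto $I$. There is $\eps>0$ such that every word maps every such interval onto an interval longer than $\eps$.
\item If $w$ and $w'$ are words with different pairs of exponents, then the closed sets
$$
\{c\in I:w(c)=w'(c)\}\quad\text{and}\quad\{(c,c')\in I^2:w'(c)=w(c')\}
$$
are nowhere dense.
\end{enumerate}
\end{lem}

\begin{proof}
There is $m$ such that $f^m(K)=g^m(K)=I$ for every interval $K$ of length $\eta$. Then $f^ig^j(K)=I$ whenever $\max(i,j)\geq m$. In particular, no word is constant on a nondegenerate interval. The existence of $\eps$ follows by compactness, which proves (i). It also follows that the second set in (ii) contains no rectangle.

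Suppose that $w=w'$ on a nondegenerate interval $K$. By commutativity, $w=w'$ on every $f^m(K)$, and hence on $I$. Since $f$ and $g$ are onto, common factors can be cancelled. We get either $f^pg^q=\id$ with $p+q\geq1$, or $f^p=g^q$ with $p,q\geq1$. The first identity contradicts (i). The second makes every fixed point of $f$ periodic for $g$, which is also impossible.
\end{proof}

For $J=[a,b]\subset(0,1)$, let $\nu_J\in C(I)$ be the identity outside $J$ and affine with slopes $3,-3,3$ on the three thirds of $J$. This is the regular $3$-fold window perturbation of the identity \cite{BT,CO}, or a simple fold in the terminology of \cite{HO}. It has three branches, with ranges $[0,b]$, $[a,b]$ and $[a,1]$. The first two meet at the value $b$, and the last two at the value $a$.

\begin{lem}\label{lem:onefold}
Let $\Gamma$ be an arc and $\psi\colon\Gamma\to I$ a continuous surjection. Assume that $\psi$ takes neither of the values $a,b$ at an end of $\Gamma$ or at a point of local extremum. Then
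$$
M:=\{(z,s)\in\Gamma\times I:\psi(z)=\nu_J(s)\}
$$
contains exactly one continuum $\Gamma'$ which projects onto $\Gamma$, and $\Gamma'$ is an arc. The projection runs forth, back and forth over finitely many disjoint arcs $Q$, which miss the ends of $\Gamma$ and satisfy $\psi(Q)=J$. It is one-to-one elsewhere.
\end{lem}

\begin{proof}
Let the arcs $Q$ be the components of $\psi^{-1}(J)$ that are mapped onto $J$. There is at least one of them, and there are finitely many by uniform continuity. By the assumption, $\psi$ takes the values $a$ and $b$ on $Q$ only at the ends of $Q$, and these are not ends of $\Gamma$.

Let $L$ be the closure of a component of the complement of these arcs. Then $\psi(L)$ does not contain $J$. So $\psi<b$ on $L$ if $L$ meets some $Q$ at the value $a$, and $\psi>a$ on $L$ if it meets some $Q$ at the value $b$. Lift $L$ to $M$ by the first branch of $\nu_J$ in the former case, and by the third branch in the latter. Lift each $Q$ by all three branches. The union of these lifts is an arc $\Gamma'$ of the required form.

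Let $(z,s)\in M\setminus\Gamma'$. Then $z$ lies in some $L$ and in no $Q$. By symmetry, assume that $\psi<b$ on $L$. Then $s$ belongs to the second or the third branch, and $\psi(z)\in J$. Since the arcs $Q$ are components of $\psi^{-1}(J)$, there is a point with $\psi<a$ between $z$ and any $Q$ adjacent to $L$. Hence $z$ lies in an arc $K\subset L$ each end of which is such a point or an end of $\Gamma$. The points of $M$ over $K$ that belong to the second or the third branch form a closed and open subset of $M$. This set contains $(z,s)$ and does not project onto $\Gamma$.

Consequently, a continuum in $M$ which projects onto $\Gamma$ is contained in $\Gamma'$. It contains both ends of $\Gamma'$, so it is equal to $\Gamma'$.
\end{proof}

\subsection{Folding a commuting pair}

\begin{defn}
A finite family $\cJ$ of nondegenerate closed intervals in $(0,1)$ is \emph{in general position} if the endpoints of its members are all distinct and their set $C$ satisfies:
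\begin{enumerate}[(G1)]
\item for no word $w$ is $w(0)$, $w(1)$ or a local extreme value of $w$ contained in $C$;
\item $w'(c)\neq w(c')$ for all $c,c'\in C$ and all distinct words $w,w'$.
\end{enumerate}
\end{defn}

A continuous function on $I$ has only countably many local extreme values. So, by Lemma~\ref{lem:words}(ii) and the Baire theorem, every finite family can be put in general position by moving its endpoints arbitrarily little.

The next lemma replaces the measure-preserving perturbations of \cite{CO}.

\begin{lem}\label{lem:cover}
Let $\cJ$ be in general position and let $\eta>0$. Suppose that no word maps an interval of length $\eta$ into a member of $\cJ$. Then there are $(f',g')\in\cA$ and $\phi\in C(I)$ such that:
\begin{enumerate}[(i)]
\item $\phi f'=f\phi$ and $\phi g'=g\phi$;
\item $\rho(\phi,\id)<2\eta$;
\item for every $J\in\cJ$ there is $s\in C(I)$ with $\phi=\nu_Js$.
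\end{enumerate}
\end{lem}

\begin{proof}
Consider the compact space
$$
M:=\big\{(t,(s_{w,J}))\in I\times I^{\cW\times\cJ}:\nu_J(s_{w,J})=w(t)\text{ for all }w,J\big\}.
$$
We regard $t$ as a function on $M$. Enumerate $\cW\times\cJ$ as $(w_k,J_k)$, $k\geq1$. Let $M_k$ be the projection of $M$ to the coordinate $t$ and the first $k$ further coordinates, so that $M_0=I$.

\emph{Step 1. Each $M_k$ contains exactly one continuum $\Gamma_k$ with $t(\Gamma_k)=I$. It is an arc whose ends lie over $0$ and $1$.}

This is clear for $k=0$. Assume it for $k$, and let $\psi:=w_{k+1}\circ t$ on $\Gamma_k$. We check the assumption of Lemma~\ref{lem:onefold}. Let $\psi(z)=c$ be an endpoint of $J_{k+1}$, and put $t_0:=t(z)$. By (G1), $t_0\notin\{0,1\}$, so $z$ is not an end of $\Gamma_k$.

For $i\leq k$, the point $c':=w_i(t_0)$ is not an endpoint of $J_i$. If $w_i=w_{k+1}$, this holds because all endpoints are distinct. Otherwise it follows from (G2), since $w_i(c)=w_{k+1}(c')$. Hence $t$ is one-to-one near $z$, and so it maps a neighbourhood of $z$ in $\Gamma_k$ homeomorphically onto a neighbourhood of $t_0$. By (G1), $\psi$ has no local extremum at $z$.

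A continuum in $M_{k+1}$ which $t$ maps onto $I$ must project onto $\Gamma_k$. Thus Lemma~\ref{lem:onefold} completes the induction.

It follows that $\Gamma:=\underleftarrow{\lim}\,\Gamma_k$ is the only continuum in $M$ with $t(\Gamma)=I$.

\emph{Step 2. The continuum $\Gamma$ is an arc.}

For $l\geq k$ let $p_{k,l}\colon\Gamma_l\to\Gamma_k$ be the projection. For a nondegenerate arc $K\subset\Gamma_k$, let $N_l(K)$ be the largest $m$ such that some points $z_0<\dots<z_m$ of $\Gamma_l$ are sent by $p_{k,l}$ alternately to the two ends of $K$. It is finite by uniform continuity.

The arc $\Gamma_{l+1}$ arises from $\Gamma_l$ by tripling arcs $Q$ with $w_{l+1}(t(Q))=J_{l+1}$. If $w_{l+1}(t(K))\not\subset J_{l+1}$, then no $p_{k,l}(Q)$ contains both ends of $K$, and the tripling creates no new alternations. Therefore
\begin{equation}\label{eq:count}
w_{l+1}(t(K))\not\subset J_{l+1}\quad\Longrightarrow\quad N_{l+1}(K)=N_l(K).
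\end{equation}
Since $t$ is finite-to-one on $\Gamma_k$, the interval $t(K)$ is nondegenerate. By Lemma~\ref{lem:words}(i) and \eqref{eq:count}, the sequence $N_l(K)$ is eventually constant. Denote its limit by $N(K)$.

Finitely many pairwise disjoint subcontinua of $\Gamma$ have pairwise disjoint projections to $\Gamma_l$ for all large $l$. Hence
\begin{equation}\label{eq:disjoint}
\begin{gathered}
\text{at most $N(K)$ pairwise disjoint subcontinua of $\Gamma$}\\
\text{have projections to $\Gamma_k$ containing $K$.}
\end{gathered}
\end{equation}

A continuum which is not locally connected contains infinitely many pairwise disjoint subcontinua with diameters bounded away from zero \cite[Chapter~V]{Nad}. If $\Gamma$ contained such a family, then for some $k$ the projections of infinitely many of its members would contain a common nondegenerate arc of $\Gamma_k$. This contradicts \eqref{eq:disjoint}. So $\Gamma$ is locally connected, and a nondegenerate locally connected arc-like continuum is an arc \cite[Chapter~XII]{Nad}.

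\emph{Step 3. The lifted maps.}

Define commuting continuous self-maps of $M$ by
$$
\tilde f(t,(s_{w,J})):=(f(t),(s_{wf,J})),\qquad
\tilde g(t,(s_{w,J})):=(g(t),(s_{wg,J})).
$$
By the uniqueness of $\Gamma$, both map $\Gamma$ onto itself. The fibres of $t$ are products of finite sets, so every nondegenerate arc $K\subset\Gamma$ has a nondegenerate image $t(K)$. For large $m$ we get $t(\tilde f^m(K))=f^m(t(K))=I$, and hence $\tilde f^m(K)=\Gamma$. Thus $\tilde f$ is leo on $\Gamma$, and so is $\tilde g$. They have no common periodic point, because $t$ would send it to a common periodic point of $f$ and $g$.

\emph{Step 4. A parametrization of $\Gamma$.}

No proper subarc of $\Gamma$ is mapped onto $I$ by $t$, so the ends of $\Gamma$ lie over $0$ and $1$. Order $\Gamma$ accordingly. By the assumption on $\eta$ and \eqref{eq:count}, we have $N(K)=1$ for every interval $K\subset\Gamma_0=I$ of length $\eta$.

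Suppose that $z<z'$ and $t(z)-t(z')>\eta$. Choose such a $K$ inside the open interval $(t(z'),t(z))$. Then $K$ is covered both by the arc from $z$ to $z'$ and by an initial arc ending before $z$, contrary to \eqref{eq:disjoint}. Therefore the continuous nondecreasing surjection $z\mapsto\max_{z''\leq z}t(z'')$ differs from $t$ by at most $\eta$. Approximating it by a homeomorphism, we find a homeomorphism $\kappa\colon\Gamma\to I$ with $|\kappa-t|<2\eta$.

Put $f':=\kappa\tilde f\kappa^{-1}$, $g':=\kappa\tilde g\kappa^{-1}$ and $\phi:=t\kappa^{-1}$. Then $(f',g')\in\cA$, and (i) and (ii) hold. Condition (iii) holds with $s:=s_{\id,J}\,\kappa^{-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:generic}}

The passage from local to global crookedness in the next proof is that of \cite{CO,MT}.

\begin{lem}\label{lem:dense}
Let $(f,g)\in\cA$, let $i,j\geq0$ with $i+j\geq1$, and let $\delta>0$. Then arbitrarily near $(f,g)$ there is a pair $(f',g')\in\cA$ such that some iterate of $(f')^i(g')^j$ is $\delta$-crooked.
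\end{lem}

\begin{proof}
Let $0<\eta<\delta/5$, and take $\eps$ from Lemma~\ref{lem:words}(i). Choose $m$ so that $h:=(f^ig^j)^m$ maps every interval of length $\eps$ onto $I$. Then choose $0<\gamma<\eps$ so that $|x-y|<\gamma$ implies $|h(x)-h(y)|<\eta$.

By compactness, there is a finite family $\cJ$ of intervals shorter than $\eps$ with the following property. Every interval $K\subset I$ with length in $[\gamma,\eps]$ contains in its interior a member of $\cJ$ whose endpoints are at distance less than $\gamma$ from the corresponding endpoints of $K$. This property survives small changes of $\cJ$, so we may assume that $\cJ$ is in general position. Let $f',g',\phi$ be given by Lemma~\ref{lem:cover}.

We claim that $h\phi$ is $\eta$-crooked. Let $c,d\in I$. We may assume that $h\phi(c)\neq h\phi(d)$. Moving from $\phi(c)$ to $\phi(d)$, let $b$ be the first point where $h$ equals $h\phi(d)$, and let $a$ be the last point before $b$ where $h$ equals $h\phi(c)$. Strictly between $a$ and $b$ the map $h$ omits both values, so $|a-b|\leq\eps$. Also $|a-b|\geq\gamma$ unless $|h(a)-h(b)|<\eta$, and in that case we can take $c'=d'=c$.

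So there is $J\in\cJ$ lying strictly between $a$ and $b$, with endpoints at distance less than $\gamma$ from $a$ and $b$. Write $\phi=\nu_Js$. The points $\phi(c)$ and $\phi(d)$ lie on opposite sides of $J$, and hence so do $s(c)$ and $s(d)$. On the way from $c$ to $d$, the map $s$ therefore passes through the two turning points of $\nu_J$ in order, say at $c'$ and then at $d'$. We have $|\phi(c')-b|<\gamma$ and $|\phi(d')-a|<\gamma$. The claim follows from the choice of $\gamma$.

Let $h':=((f')^i(g')^j)^m$. Then $\phi h'=h\phi$, so $\rho(h',h\phi)<2\eta$. By Observation~\ref{obs:stable}, $h'$ is $5\eta$-crooked. Finally,
$$
\rho(f',f)\leq\rho(f',\phi f')+\rho(f\phi,f)<2\eta+\sup_{|x-y|\leq2\eta}|f(x)-f(y)|,
$$
and similarly for $g$. The right-hand side tends to $0$ with $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
For $N\geq1$, let $U_N$ be the set of $(f,g)\in\overline{\cA}$ such that $f^N$ and $g^N$ have no common fixed point. It is open by the compactness of $I$, and it is dense because it contains $\cA$.

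For $i,j\geq0$ with $i+j\geq1$ and for $k\geq1$, let $U_{i,j,k}$ be the set of $(f,g)\in\overline{\cA}$ such that some iterate of $f^ig^j$ is $\delta$-crooked for some $\delta<1/k$. It is open by Observation~\ref{obs:stable} and dense by Lemma~\ref{lem:dense}.

The intersection $\mathcal{T}$ of all these sets is a dense $G_\delta$ subset of $\overline{\cA}$, and its elements satisfy (a) and (b).
\end{proof}

\section{From interval maps to commuting homeomorphisms of the pseudo-arc}\label{sec:extension}

For $h\in C(I)$, the inverse limit with the single bonding map $h$ is
$$
\underleftarrow{\lim}(I,h):=\{(x_0,x_1,\dots)\in I^{\mathbb{N}_0}:h(x_{n+1})=x_n\text{ for all }n\}.
$$
The shift $(x_0,x_1,\dots)\mapsto(h(x_0),x_0,x_1,\dots)$ is a homeomorphism of this space. We use the following criterion.

\begin{lem}[{\cite[Proposition~4]{MT}}]\label{lem:MT}
Let $h\in C(I)$ be onto. If for every $\delta>0$ some iterate of $h$ is $\delta$-crooked, then $\underleftarrow{\lim}(I,h)$ is the pseudo-arc.
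\end{lem}

\begin{proof}[Proof of Corollary~\ref{cor:pseudoarc}]
The first statement follows from Theorem~\ref{thm:generic} and Lemma~\ref{lem:MT}.

The set $\mathcal{T}$ is nonempty by Theorems~\ref{thm:main} and~\ref{thm:generic}. Fix $(f,g)\in\mathcal{T}$ and let $P:=\underleftarrow{\lim}(I,fg)$. Since $f$ and $g$ commute with $fg$, applying them coordinatewise defines commuting continuous maps $\hat f,\hat g\colon P\to P$. Their composition, in either order, is the shift. Hence both are homeomorphisms, and they generate an action of $\Z^2$ on the pseudo-arc $P$.

If $x\in P$ had a finite orbit, then $\hat f^N(x)=\hat g^N(x)=x$ for some $N\geq1$. The coordinate $x_0$ would be periodic for both $f$ and $g$, contrary to Theorem~\ref{thm:generic}(a).
\end{proof}

\end{document}
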